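\documentclass[11pt,reqno]{amsart}

\numberwithin{equation}{section}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathop{\mathbb{E}}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\Maj}{\operatorname{Maj}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Character sums and digit polynomials]{Character sums twisted by polynomials in the binary digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

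\begin{abstract}
We show that the Legendre symbol modulo a large $n$-bit prime has correlation at most $\exp(-n^{\epsilon})$ with every polynomial of degree at most $n^{1/4-\epsilon}$ in the binary digits, over any fixed prime field. Hence quadratic residuosity is hard on average for bounded depth circuits with counting gates modulo a prime. Similar bounds hold for mixed character sums with rational singularities.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Fix a prime $\ell$, and let $p$ be a prime with $n$ binary digits. If $P$ is a polynomial over $\bF_\ell$ and $x\geq 0$ is an integer with binary digits $x_0,x_1,\dots$, we write $P(x)$ for $P(x_0,x_1,\dots)$. Let $I$ be any set of $p$ consecutive non-negative integers, for instance $\{0,\dots,p-1\}$.

Our first result is the following estimate.

\begin{theorem}\label{Main}
There is $c=c(\ell)>0$ such that, for every non-principal Dirichlet character $\chi$ modulo $p$ and every $P$ of degree at most $d$, where $d\geq1$,
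\begin{equation}\label{MainEq}
\Big|\sum_{x\in I}\chi(x)e_\ell(P(x))\Big|\ll_\ell p\,d^5\exp\big(-c\,n^{1/3}d^{-4/3}\big).
\end{equation}
\end{theorem}

The bound is $o(p)$ throughout the range $d\leq n^{1/4}/\log n$. Nothing is required of $P$ apart from its degree, and nothing is required of the digits of $p$.

At the price of smaller exponents, the character can be replaced by a summand of Weil type.

\begin{theorem}\label{Mixed}
For each $s\in\mathbb N$ there is $c=c(\ell,s)>0$ with the following property for all large $p$. Let $h_1,\dots,h_s\in\bF_p$ be distinct, let $\chi_1,\dots,\chi_s$ be characters modulo $p$, and let $g\in\bF_p(x)$ have degree at most $s$ and no finite pole outside $\{-h_1,\dots,-h_s\}$. Suppose that some $\chi_i$ is non-principal or that $g$ has a finite pole. If $\deg P\leq n^c$, then
\[
\Big|\sum_{x\in I}\chi_1(x+h_1)\cdots\chi_s(x+h_s)\,e_p(g(x))\,e_\ell(P(x))\Big|\leq p\exp(-n^c),
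\]
where the terms with $x\equiv-h_i$ are omitted.
\end{theorem}

This covers patterns of consecutive quadratic residues, the Kloosterman phases $e_p(a/x+bx)$ with $a\neq0$, and the quadratic character of a cubic with three distinct roots in $\bF_p$.

The interest of these sums comes from circuit complexity. The class $\AC[\ell]$ consists of the functions computed by circuits of bounded depth and polynomial size whose gates are NOT, and AND, OR and $\mathrm{MOD}_\ell$ of unbounded fan-in. Razborov \cite{R87} and Smolensky \cite{S87} showed that such functions are approximated by polynomials over $\bF_\ell$ of degree $(\log n)^{O(1)}$, and deduced that counting functions lie outside the class. For the basic predicate of modular arithmetic one can ask:

\begin{question}\label{QRQuestion}
Can an $\AC[\ell]$ circuit, which may depend on $p$, decide with a fixed positive advantage whether a random residue is a square modulo $p$?
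\end{question}

Theorem \ref{Main} gives a negative answer. It also shows that the quadratic residuosity assumption of Goldwasser and Micali \cite{GM84}, and the unpredictability of the predicate of Blum and Micali \cite{BM84}, hold unconditionally for such circuits, even when their size is subexponential.

\begin{corollary}\label{Circuits}
Fix $\rho\in\mathbb N$ and $0<\gamma<\frac1{4\rho+3}$, and let $n$ be large. Let $\sC$ be a circuit with the above gates, of depth $\rho$ and size at most $\exp(n^\gamma)$, and let $p\neq p'$ be $n$-bit primes.
\begin{enumerate}
\item On a uniformly random $x\in\{1,\dots,p-1\}$, the circuit decides correctly whether $x$ is a square modulo $p$ with probability at most $\frac12+\exp(-n^\gamma)$. The same holds for deciding whether the discrete logarithm of $x$, to a given primitive root, lies in $[0,\frac{p-1}2)$.
\item The probabilities that $\sC$ accepts a random square unit modulo $pp'$, and a random non-square of Jacobi symbol $1$, differ by at most $\exp(-n^\gamma)$.
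\end{enumerate}
\end{corollary}

Boolean functions that compute the Legendre symbol were studied by Coppersmith and Shparlinski \cite{CS00}; see also \cite{Sh03,GW24}. These works bound quantities such as the degree and the sparsity of an exact representation, and give lower bounds for circuits without counting gates. Exact degree does not control approximation, as the function AND shows. Allender, Saks and Shparlinski \cite{ASS01} proved that primality and squarefreeness are not in $\AC[\ell]$, by worst-case reductions from divisibility by a small prime.

When $\ell=2$ and $d=1$ the twist in \eqref{MainEq} is a Walsh function. In that case a power saving, which is better than our bound, follows from Gauss sums and the Fourier estimate \cite[Lemma 3]{B13}. Walsh functions are also the basis of the theorems of Green \cite{G12} and Bourgain \cite{B13} on the M\"obius function. The corresponding conjectures for polynomials of higher degree are discussed in \cite{KKV26}.

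The closest earlier result is due to Kopparty \cite{K11}. He proved that the cubic residue character of $\bF_{2^n}$ has correlation $o(1)$ with all polynomials over $\bF_2$ of degree at most $n^\epsilon$, for some $\epsilon>0$. His argument is a version of the Razborov--Smolensky method in $\bF_{2^n}[X]$, and it relies on the coordinates of $\bF_{2^n}$ being linear over $\bF_2$. The digits of a residue modulo $p$ have no such structure. To our knowledge, no bound $o(p)$ was known for \eqref{MainEq} when $d$ is a large power of $\log n$, which is the range needed for Question \ref{QRQuestion}.

The plan of the proof is taken from Wang's work on analytic skew products \cite{W17}. There, if an orbit correlates with the M\"obius function, the bilinear criterion of K\'atai and Bourgain--Sarnak--Ziegler \cite{K86,BSZ13} makes two dilates of the orbit correlate. Such a relation forces the orbit to be almost periodic over long windows, and almost periodic sequences are excluded by cancellation in short intervals. We prove a quantitative form of this dichotomy for $F(x)=e_\ell(P(x))$. We split $F$ into an almost periodic part and a part whose dilates are nearly orthogonal. A character cannot correlate with either.

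In \cite{W17} almost periodicity comes from a coboundary equation and analyticity. Here it comes from the carries in a multiplication. We dilate by integers whose digits are sparse, and move $x$ inside a combinatorial cube. The cube is chosen so that, after multiplication, all of its directions meet at one digit and nowhere else. That digit then records the Hamming weight of the point in the cube. This device goes back to the reduction of counting to multiplication in \cite{FSS84,CSV84}. It follows that the correlation between dilates, as a function of a shift proportional to the Hamming weight, is an average of polynomial phases of low degree.

Polynomials of low degree can follow the Hamming weight only in a very limited way. The exponentially strong form of this fact that we need is the recent theorem of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHL26} on sums of majorities. We include a proof that works for every $\ell$.

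The method has two limits. It stops at degree $n^{1/4}$, whereas for counting functions the Razborov--Smolensky method reaches $n^{1/2}$. It also needs the points $h_i$ to lie in $\bF_p$, so it says nothing about the character of an irreducible quadratic.\newline

\noindent{\bf Notations.} We put $e(\theta)=e^{2\pi i\theta}$ and $e_q(a)=e(a/q)$. The symbol $\bE$ denotes an average or an expectation, and $\bE_x$ is over $\bF_p$. For a vector $y$ of zeros and ones, $|y|$ is the number of ones. Complex conjugation is denoted by $\cC$. Every character, including the principal one, vanishes at $0$. Implied constants may depend on $\ell$ and on the integers $s$, $r$, $q$ that measure the complexity of the sum, but never on $p$ or $d$.

\section{Existence of correlated dilates}\label{DilateSec}

We first reduce both theorems to one estimate. Consider functions on $\bF_p$ of the form
\begin{equation}\label{KEq}
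K(x)=\prod_{i=1}^{s}\chi_i(x+h_i)\,e_p\Big(g_i\Big(\frac1{x+h_i}\Big)\Big),\qquad K(-h_i)=0.
\end{equation}
Here the $h_i\in\bF_p$ are distinct, and $g_i\in\bF_p[X]$ has no constant term and has degree less than $r_i$, where $r_i\geq1$. The point $-h_i$ is \emph{singular} if $\chi_i$ is non-principal or $g_i\neq0$. We say that $K$ is \emph{reduced of complexity} $r=r_1+\dots+r_s$ if it has at least one singular point. From now on
\[R=2^r-1.\]

Let $[x]$ be the representative of $x\in\bF_p$ in $I$. A function $F:\bF_p\to\bC$ is \emph{digital of degree $d$ with $q$ factors} if
\[F(x)=\prod_{\nu=1}^qe_\ell\big(P_\nu([x+z_\nu])\big),\qquad z_\nu\in\bF_p,\quad\deg P_\nu\leq d.\]

\begin{proposition}\label{Technical}
Let $K$ be reduced of complexity $r$, and let $F$ be digital of degree $d\geq1$ with $q$ factors. Then, for some $c=c(\ell,r)>0$,
\[\Big|\bE_xF(x)K(x)\Big|\ll d^5\exp\Big(-c\,\big(n/d^{4R}\big)^{\frac1{2R+1}}\Big).\]
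\end{proposition}

Theorem \ref{Main} is the case $r=q=1$.

\begin{proof}[Proof of Theorem \ref{Mixed}, assuming Proposition \ref{Technical}]
Put $F(x)=e_\ell(P([x]))$. By partial fractions, the rest of the summand is $K(x)e_p(g_0(x))$, where $K$ is reduced of bounded complexity and $g_0$ is a polynomial of degree at most $s$. For $u\in\bF_p^s$ write
\[\Delta_u\Phi(x)=\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}\Phi(x+\omega\cdot u).\]
The function $\Delta_ue_p(g_0)$ does not depend on $x$. So $s$ steps of Weyl differencing give
\[\Big|\bE_xF(x)K(x)e_p(g_0(x))\Big|^{2^s}\leq\bE_u\Big|\bE_x\Delta_uF(x)\,\Delta_uK(x)\Big|.\]
Outside a proportion $O(1/p)$ of the $u$, the points $h_i+\omega\cdot u$ are all distinct, and then $\Delta_uK$ is reduced of bounded complexity. Moreover $\Delta_uF$ is digital with $2^s$ factors, and its degree is at most that of $P$. The theorem now follows from Proposition \ref{Technical} if $c$ is small enough.
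\end{proof}

The next lemma plays the part of the bilinear criterion, to which it reduces when $r=1$. Let $t_1,\dots,t_r$ be independent random elements of $\bF_p$ whose sum is never zero. Take two independent copies $(t_j^0)$ and $(t_j^1)$ of this tuple, and for $\omega\in\{0,1\}^r$ set
\begin{equation}\label{FrameEq}
t_\omega=\sum_{j=1}^rt_j^{\omega_j},\qquad a_\omega=\prod_{\omega'\neq\omega}t_{\omega'}.
\end{equation}

\begin{lemma}\label{Box}
If $K$ is reduced of complexity $r$, then for every $G:\bF_p\to\bC$,
\[
\Big|\bE_xG(x)K(x)\Big|^{2^r}\leq\bE_{t^0,t^1}\ \max_{(z_\omega)}\Big|\bE_x\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}G(a_\omega x+z_\omega)\Big|,
\]
where the maximum is over all choices of $z_\omega\in\bF_p$.
\end{lemma}

\begin{proof}
Label the indices $1,\dots,r$ so that exactly $r_i$ of them carry the label $i$, and put $\eta_j=h_i$ when $j$ has label $i$. Write $t=t_1+\dots+t_r$, and substitute
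\[x=\frac1t\Big(z-\sum_j\eta_jt_j\Big).\]
For fixed $(t_j)$ this is a bijection $z\mapsto x$ of $\bF_p$. We have $x+h_i=u_i/t$, where
\[u_i=z+\sum_j(h_i-\eta_j)t_j\]
does not involve any $t_j$ of label $i$. The $i$-th factor of \eqref{KEq} is zero if $u_i=0$, and otherwise it equals
\[\overline{\chi_i(t)}\,\chi_i(u_i)\,e_p\big(g_i(t/u_i)\big).\]
As a polynomial in the $r_i$ variables of label $i$, the phase $g_i(t/u_i)$ has degree less than $r_i$. Each of its monomials therefore omits one of these variables. Grouping the monomials accordingly, we obtain
\[K(x)=\overline{\chi_1\cdots\chi_s}(t)\prod_{j=1}^r\phi_j(z,t_1,\dots,t_r),\]
where $|\phi_j|\leq1$ and $\phi_j$ does not depend on $t_j$.

Put $\Phi(z,t_1,\dots,t_r)=\overline{\chi_1\cdots\chi_s}(t)G(x)$. Applying the Cauchy--Schwarz inequality once for each $j$ removes the functions $\phi_j$. This is the box inequality (see \cite[Appendix B]{GT10}):
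\[
\Big|\bE\,\Phi\prod_j\phi_j\Big|^{2^r}\leq\bE_{t^0,t^1}\bE_z\prod_\omega\cC^{|\omega|}\Phi(z,t_1^{\omega_1},\dots,t_r^{\omega_r}).
\]
The factor with index $\omega$ is a unimodular number independent of $z$, multiplied by $\cC^{|\omega|}G(z/t_\omega+z_\omega)$ for some $z_\omega$ independent of $z$. It remains to replace $z$ by $x\prod_\omega t_\omega$.
\end{proof}

\section{Eliminating carries}\label{CarrySec}

Let $B\geq4$ be a power of $4$. A family of integers $W_\alpha\in[0,B^J)$ will be called \emph{$(J,Z)$-separated} if all their digits in base $B$ are at most $Z$, and no two members have a non-zero digit in the same place. Along such directions a digital function keeps its degree.

\begin{lemma}\label{Cube}
Suppose $J\geq1$ and $B^J\leq\sqrt p$. Let $(W_\alpha)$ be $(J,\sqrt B)$-separated, and let $F$ be digital of degree $d$ with $q$ factors. For all $X\in\bF_p$ outside a proportion $O(J/\sqrt B)$, there is a polynomial $P_X$ over $\bF_\ell$ of degree at most $d$ with
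\[F\Big(X+\sum_\alpha y_\alpha W_\alpha\Big)=e_\ell(P_X(y))\qquad\text{for all }y_\alpha\in\{0,1\}.\]
\end{lemma}

\begin{proof}
It is enough to treat one factor $e_\ell(P([x+z]))$. The integer $X'=[X+z]$ is uniform on $I$, so its residue modulo $B^J$ is within $B^J/p$ of uniform in total variation. Outside a proportion $J/\sqrt B+2B^J/p\ll J/\sqrt B$ of the $X$, we thus have $X'+B^J\in I$, and each of the lowest $J$ digits of $X'$ in base $B$ is less than $B-\sqrt B$.

For such $X$ the integer $X'+\sum y_\alpha W_\alpha$ lies in $I$, and the addition produces no carry in base $B$. Each binary digit of the sum then depends on at most one $y_\alpha$, and so is an affine function of $y$ over $\bF_\ell$. Substituting these functions in $P$ gives $P_X$.
\end{proof}

We now choose the random variables of Lemma \ref{Box}, as integers. The aim is to find directions that become separated after multiplication by $a_\omega$, except that $M$ of them share one digit.

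\begin{lemma}\label{Collision}
Let $M\geq1$ and $B>R!$. There are positive integers $\kappa\leq R!$ and $L\ll M^{2R}$, independent of $B$, and independent random positive integers $t_1,\dots,t_r$ with sum less than $B^{L+1}$, such that the following holds with probability at least $1-r\exp(-4^rM/2)$.

Let the integers $a_\omega$ be given by \eqref{FrameEq}. There are integers $D_{\sigma,i}$, indexed by $\sigma\in\{0,1\}^r$ and $1\leq i\leq M$, such that for each $\omega\in\{0,1\}^r$ the family
\begin{equation}\label{CollisionEq}
V^\omega_{\sigma,i}=a_\omega D_{\sigma,i}-\one_{\sigma=\omega}\,\kappa B^L
\end{equation}
is $(2L+1,R!)$-separated.
\end{lemma}

\begin{proof}
Bose and Chowla \cite{BC62} showed that, for every prime power $N$ and every $h\geq2$, there is a set of $N$ positive integers below $N^h$ in which a sum of $h$ elements determines its summands up to order. Hence we can choose a set $\cU$ of $2r\cdot4^{r+1}M$ positive integers that has this property for $h=2R$ and satisfies $\max\cU\ll M^{2R}$. Put $L=R\max\cU$.

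Attach an indeterminate $\xi_u$ to each $u\in\cU$. Under the substitution $\xi_u=B^u$, distinct monomials of degree $2R$ become distinct powers of $B$. The same is then true in degree $R$. We regard the numbers below as polynomials in the $\xi_u$ when convenient.

Divide $\cU$ into $r$ parts, and each part into $4^{r+1}M$ pairs. Select one element from each pair, uniformly and independently, and let $t_j$ be the sum of the $\xi_u$ selected from the $j$-th part. The sum of the $t_j$ consists of distinct powers of $B$ with exponents at most $L$, so it is less than $B^{L+1}$.

Call $\xi_u$ \emph{$(j,b)$-private} if it occurs in $t_j^b$ but not in $t_j^{1-b}$. Such a variable occurs in $t_\omega$ exactly when $\omega_j=b$. By Hoeffding's inequality, with probability at least $1-r\exp(-4^rM/2)$ there are at least $4^rM$ private variables of each kind $(j,b)$. Assume that this is the case.

For each triple $(\sigma,i,\omega)$ with $\omega\neq\sigma$, let $j$ be the first coordinate in which $\omega$ and $\sigma$ differ, and choose a $(j,\omega_j)$-private variable $\xi(\sigma,i,\omega)$. There are fewer than $4^rM$ triples, so all these variables can be taken distinct. The monomials
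\[\mu_{\sigma,i}=\prod_{\omega\neq\sigma}\xi(\sigma,i,\omega)\]
have degree $R$ and are pairwise coprime.

Each $a_\omega$ is a product of $R$ linear forms with coefficients $0$ and $1$, so its coefficients lie between $0$ and $R!$. We make two observations.

(1) The monomial $\mu_{\sigma,i}$ does not occur in $a_\omega$ when $\omega\neq\sigma$. Indeed $t_\sigma$ is then a factor of $a_\omega$, and $t_\sigma$ contains none of the variables of $\mu_{\sigma,i}$.

(2) The coefficient of $\mu_{\sigma,i}$ in $a_\sigma$ is a positive integer $\kappa$ that depends only on $r$. It counts the ways to match the variables $\xi(\sigma,i,\omega)$ with the forms $t_{\omega'}$, $\omega'\neq\sigma$, so that each variable occurs in its form. Whether $\xi(\sigma,i,\omega)$ occurs in $t_{\omega'}$ depends only on $\omega+\sigma$ and $\omega'+\sigma$ modulo $2$, and $\omega'=\omega$ is one such matching.

Set $D_{\sigma,i}=B^L/\mu_{\sigma,i}$, which is an integer. By (1) and (2), $V^\omega_{\sigma,i}$ is the sum of the terms $B^L\nu/\mu_{\sigma,i}$, weighted by the coefficient of $\nu$ in $a_\omega$, over the monomials $\nu\neq\mu_{\sigma,i}$ of degree $R$. These terms are distinct powers of $B$ with exponents in $[0,2L]$.

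Suppose that two different members of the family share a place. Then $\nu/\mu=\nu'/\mu'$ as powers of $B$, where $\mu\neq\mu'$ are two of the chosen monomials and $\nu\neq\mu$. By the choice of $\cU$, we have $\nu\mu'=\nu'\mu$ as monomials. Since $\mu$ is coprime to $\mu'$, it divides $\nu$. The degrees are equal, so $\nu=\mu$, a contradiction.
\end{proof}

\section{Sums of majorities}\label{MajSec}

For odd $m$ and $y\in\{0,1\}^m$, let $\Maj(y)$ be $1$ if $|y|>m/2$ and $0$ otherwise. When $\ell=2$, the next proposition is essentially the main theorem of \cite{CHL26}, which builds on Smolensky's dimension argument \cite{S87}. We arrange the dimension count by means of a filtration, so that it applies in every characteristic.

\begin{proposition}\label{XOR}
Let $m$ be odd, $d\geq1$, and $\varepsilon_1,\dots,\varepsilon_k\in\{\pm1\}$. For every polynomial $P$ over $\bF_\ell$ of degree at most $d$ in $y=(y^1,\dots,y^k)\in(\{0,1\}^m)^k$,
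\[
\Big|\bE_ye_\ell\Big(P(y)+\sum_{j=1}^k\varepsilon_j\Maj(y^j)\Big)\Big|\leq\ell\Big(\cos\frac\pi\ell+\frac{2d}{\sqrt m}\Big)^k.
\]
\end{proposition}

\begin{proof}
Write $m=2m'+1$. Let $V$ be the space of functions $\{0,1\}^m\to\bF_\ell$, and let $V_i$ be the subspace of polynomials of degree at most $i$. A non-zero element of $V_{m'}$ cannot vanish on $\{|y|\leq m'\}$, as one sees by evaluating it at the support of a minimal monomial. By symmetry it cannot vanish on $\{|y|>m'\}$ either. Therefore $u\mapsto u\cdot\Maj$ maps $V_{m'}$ injectively into $V/V_{m'}$.

Filter $V$ by
\[
U_i=0\ \ (i<0),\qquad U_i=V_{m'-d+i}\ \ (0\leq i\leq d),\qquad U_i=V\ \ (i>d).
\]
Multiplication by a variable raises the index by at most $1$. Multiplication by $\Maj$ raises it by at most $d+1$, and so induces an operator $N$ of degree $d+1$ on the graded space $\gr V$. This operator maps $U_0=V_{m'-d}$ injectively into $U_{d+1}/U_d=V/V_{m'}$, and it is zero on the other graded pieces. Thus $N$ has $a=\dim V_{m'-d}$ Jordan blocks of size $2$, and $b$ blocks of size $1$, where
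\begin{equation}\label{XOREq1}
2a\leq2^m,\qquad b=2^m-2a\leq2d\binom m{m'}\leq2^m\frac{2d}{\sqrt m}.
\end{equation}

Give $V^{\otimes k}$, the space of functions of $y$, the tensor product filtration. For $\beta\in\bF_\ell$ let $T_\beta$ be multiplication by $P+\sum\varepsilon_j\Maj(y^j)-\beta$. The term $P-\beta$ raises the index by at most $d$. Hence $T_\beta$ raises it by at most $d+1$, and the induced operator of degree $d+1$ on $(\gr V)^{\otimes k}$ is
\[\cN=\varepsilon_1N_1+\dots+\varepsilon_kN_k,\]
where $N_j$ acts on the $j$-th factor. In a basis adapted to the filtration, $T_\beta$ is block triangular with the blocks of $\cN$ on the diagonal. So $\dim\ker T_\beta$ is at most $\dim\ker\cN$, which is the number of Jordan blocks of $\cN$.

To count these, let $\mathsf J_i$ denote a nilpotent Jordan block of size $i$, with $\mathsf J_0=0$. On a tensor product we take the sum of the operators on the factors; the signs $\varepsilon_j$ do not affect Jordan types. We have
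\begin{equation}\label{XOREq2}
\mathsf J_i\otimes\mathsf J_2\cong\mathsf J_{i+1}\oplus\mathsf J_{i-1}\quad(1\leq i<\ell),\qquad\mathsf J_\ell\otimes\mathsf J_2\cong\mathsf J_\ell\oplus\mathsf J_\ell.
\end{equation}
Indeed, multiplication by $X+Y$ on $\bF_\ell[X,Y]/(X^i,Y^2)$ has a cokernel of dimension at most $2$, hence at most two blocks. Also $(X+Y)^{i+1}=0$, while $(X+Y)^i=iX^{i-1}Y$ vanishes for $i=\ell$ and not for $i<\ell$.

Give $\mathsf J_i$ the weight $\sin(\pi i/\ell)/\sin(\pi/\ell)$, and extend it additively to direct sums. This weight is $0$ for $i=\ell$ and at least $1$ for $1\leq i<\ell$. By \eqref{XOREq2}, tensoring with $\mathsf J_2$ multiplies it by $2\cos\frac\pi\ell$, and no block of size greater than $\ell$ is ever produced. So $\cN$ has at most $(2a\cos\frac\pi\ell+b)^k$ blocks of size less than $\ell$. It has at most $2^{mk}/\ell$ blocks of size $\ell$.

Let $\pi_\beta=2^{-mk}\dim\ker T_\beta$. This is the probability that $P+\sum\varepsilon_j\Maj(y^j)$ equals $\beta$. By \eqref{XOREq1},
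\[\pi_\beta\leq\frac1\ell+\delta,\qquad\delta=\Big(\cos\frac\pi\ell+\frac{2d}{\sqrt m}\Big)^k.\]
Since $\sum_\beta e_\ell(\beta)=0$, we conclude that
\[\Big|\sum_\beta\pi_\beta e_\ell(\beta)\Big|\leq\sum_\beta\Big(\frac1\ell+\delta-\pi_\beta\Big)=\ell\delta.\qedhere\]
\end{proof}

Now let $k$ be even and $M=km$. For $y=(y^1,\dots,y^k)\in\{0,1\}^M$ define
\begin{equation}\label{WeightEq}
\psi(y)=\prod_{j=1}^ke\Big(\frac{\Maj(y^j)-\frac12}\ell\Big),\qquad w(y)=|y|-\frac M2.
\end{equation}
Although $\psi$ is nearly orthogonal to polynomials of low degree, it has a much larger correlation with the middle layer of the cube.

\begin{lemma}\label{Layer}
The number $A=\bE_y\psi(y)\one_{w(y)=0}$ is real, and
\[A\geq\frac1{4\pi\ell\sqrt m}\Big(\cos\frac\pi\ell+\frac1{8\ell^2}\Big)^k.\]
\end{lemma}

\begin{proof}
For $y^1$ uniform in $\{0,1\}^m$ put $Z=(2|y^1|-m)/\sqrt m$. The factor of $\psi$ that belongs to $y^1$ is $\exp(\frac{\pi i}\ell\operatorname{sgn}Z)$. As $w$ is integer valued, $A=\int_{-1/2}^{1/2}\varphi(\beta)^k\,\mathrm d\beta$, where
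\[\varphi(\beta)=\bE\exp\Big(\frac{\pi i}\ell\operatorname{sgn}Z+\pi i\sqrt m\,\beta Z\Big).\]
The distribution of $Z$ is symmetric. So $\varphi$ is real, and with $\theta=-\pi\sqrt m\,\beta$,
\[\varphi(\beta)=\cos\frac\pi\ell\cdot\bE\cos(\theta Z)+\sin\frac\pi\ell\cdot\bE\sin(\theta|Z|).\]
We have $\bE Z^2=1$ and $\bE Z^4\leq3$, so that $\bE|Z|\geq\frac12$ by H\"older's inequality. We use $\cos u\geq1-u^2/2$ and $\sin u\geq u-u^2/2$ for $u\geq0$, together with $\sin\frac\pi\ell\geq\frac2\ell$. These give
\[\varphi(\beta)\geq\cos\frac\pi\ell+\frac\theta\ell-\theta^2\geq\cos\frac\pi\ell+\frac1{8\ell^2}\qquad\text{for }\frac1{4\ell}\leq\theta\leq\frac1{2\ell}.\]
This is an interval of $\beta$ of length $(4\pi\ell\sqrt m)^{-1}$. Elsewhere $\varphi^k\geq0$, because $k$ is even.
\end{proof}

\section{Almost periodicity}\label{PeriodicSec}

Let $F$ and $K$ be as in Proposition \ref{Technical}. We separate from $F$ an almost periodic part, and show that the remainder does not correlate with $K$.

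Let $m$ be the least odd integer with $m\geq(32\ell^2d)^2$, and let $k\geq2$ be an even integer, to be chosen at the end. Put
\[
\lambda=\cos\frac\pi\ell+\frac1{16\ell^2},\qquad M=km,\qquad H=(16\ell^2)^{2k}.
\]
Let $B$ be the least power of $4$ with $\sqrt B\geq R!\,H^{2^r}$. Take $\kappa$ and $L$ from Lemma \ref{Collision}, and set
\[J=2L+1,\qquad Q=\kappa B^L.\]
For later use we record that
\begin{equation}\label{SizeEq}
\cos\frac\pi\ell+\frac{2d}{\sqrt m}\leq\lambda,\qquad H^{-\frac12}\leq\lambda^k,\qquad J\ll(kd^2)^{2R},\qquad\log B\ll k.
\end{equation}
Throughout this section we assume
\begin{equation}\label{FitEq}
B^J\leq\sqrt p.
\end{equation}

For $u\in\bF_p$ let
\[F_u(x)=\bE_{1\leq b\leq H}F(x-bu).\]
Then $|F_u(x+u)-F_u(x)|\leq2/H$, so $F_u$ is almost periodic with period $u$ over windows of $o(H)$ periods. Note that $F_0=F$. With $\psi$ and $w$ as in \eqref{WeightEq}, define
\begin{equation}\label{SplitEq}
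G=\bE_y\psi(y)F_{Qw(y)}=A\cdot F+\bE_y\psi(y)\one_{w(y)\neq0}F_{Qw(y)}.
\end{equation}
Thus $|G|\leq1$, and $A\cdot F$ differs from $G$ by an average of almost periodic functions. The main point of the proof is that the dilates of $G$ from Section \ref{CarrySec} are nearly orthogonal.

\begin{lemma}\label{Orthogonal}
Suppose that the integers $a_\omega$ satisfy the conclusion of Lemma \ref{Collision}. Then for all $z_\omega\in\bF_p$,
\begin{equation}\label{OrthogonalEq}
\Big|\bE_x\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}G(a_\omega x+z_\omega)\Big|\ll\lambda^{2^rk}+\frac J{\sqrt B}.
\end{equation}
\end{lemma}

\begin{proof}
Each $t_\omega$ is a positive integer less than $B^{L+1}<p$. Hence each $a_\omega$ is invertible modulo $p$.

Expand every copy of $G$, using variables $1\leq b_\omega\leq H$ and $y_\omega\in\{0,1\}^M$. It suffices to bound, for fixed $(b_\omega)$, the average
\begin{equation}\label{OrthogonalEq1}
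\bE_{(y_\omega)}\ \prod_\omega\cC^{|\omega|}\psi(y_\omega)\cdot\bE_x\prod_\omega\cC^{|\omega|}F\Big(a_\omega x+z_\omega-b_\omega Q\Big(|y_\omega|-\frac M2\Big)\Big).
\end{equation}
In the inner average replace $x$ by $x+\sum_{\sigma,i}y_{\sigma,i}\,b_\sigma D_{\sigma,i}$. By \eqref{CollisionEq}, this adds
\[b_\omega Q|y_\omega|+\sum_{\sigma,i}y_{\sigma,i}\,b_\sigma V^\omega_{\sigma,i}\]
to the argument of the factor with index $\omega$. The term in $|y_\omega|$ cancels, and the argument becomes
\[
X_\omega+\sum_{\sigma,i}y_{\sigma,i}\,b_\sigma V^\omega_{\sigma,i},\qquad X_\omega=a_\omega x+z_\omega+b_\omega Q\frac M2.
\]
The point $X_\omega$ does not depend on the $y_{\sigma,i}$, and it is uniform in $\bF_p$ when $x$ is. Since $R!\,H\leq\sqrt B$, the family $(b_\sigma V^\omega_{\sigma,i})$ is $(J,\sqrt B)$-separated for each $\omega$.

We now exchange the two averages and apply Lemma \ref{Cube} to each $\omega$. For all $x$ outside a proportion $O(J/\sqrt B)$, the product of the $2^r$ values of $F$ and $\overline F$ equals $e_\ell(P(y))$, where $P$ has degree at most $d$ in all the variables $y_{\sigma,i}$ together.

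Up to a unimodular constant, $\prod_\omega\cC^{|\omega|}\psi(y_\omega)$ is $e_\ell$ of a signed sum of $2^rk$ majorities on disjoint blocks of $m$ variables. By Proposition \ref{XOR} and \eqref{SizeEq}, the average over $y$ is at most $\ell\lambda^{2^rk}$ in absolute value for each such $x$. The remaining $x$ contribute $O(J/\sqrt B)$ to \eqref{OrthogonalEq1}.
\end{proof}

\begin{corollary}\label{Remainder}
We have $\big|\bE_xG(x)K(x)\big|\ll d^4\lambda^k$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{Box} with the random variables of Lemma \ref{Collision}, whose sum is non-zero modulo $p$ by \eqref{FitEq}. Lemma \ref{Orthogonal} gives
\[
\Big|\bE_xG(x)K(x)\Big|^{2^r}\ll\lambda^{2^rk}+\frac J{\sqrt B}+\exp(-4^rM/2).
\]
Take $2^r$-th roots. Because $2R<2^{r+1}$, it follows from \eqref{SizeEq} and the choice of $B$ that
\[(J/\sqrt B)^{2^{-r}}\ll k^2d^4H^{-1}\ll d^4H^{-\frac12}\leq d^4\lambda^k.\]
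The last term contributes at most $e^{-M}\leq(16\ell^2)^{-k}\leq\lambda^k$.
\end{proof}

\section{Averages in short intervals}\label{ShortSec}

It remains to show that $K$ does not correlate with the almost periodic functions in \eqref{SplitEq}. In \cite{W17} the corresponding step uses the theorem of Matom\"aki, Radziwi\l\l{} and Tao. For characters a second moment computation is enough, as in Davenport and Erd\H{o}s \cite{DE52}. It rests on Weil's bound, which we use in the following form.

\begin{proposition}[\cite{W48}; see also \cite{CP06}]\label{Weil}
If $K$ is reduced of complexity $r$, then $\big|\sum_{x\in\bF_p}K(x)\big|\ll_r\sqrt p$.
\end{proposition}

\begin{lemma}\label{Short}
Let $K$ be reduced of complexity $r<p$. For $u\in\bF_p^\times$ and $1\leq H\leq p$,
\[\bE_x\Big|\bE_{1\leq b\leq H}K(x+bu)\Big|^2\ll\frac1H+\frac1{\sqrt p}.\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of singular points of $K$. It is neither empty nor all of $\bF_p$, so $\Sigma-v\neq\Sigma$ for every $v\neq0$. At a point of the symmetric difference of these two sets, exactly one of $K(x+v)$ and $\overline{K(x)}$ is singular. Their product is therefore reduced, of complexity at most $2r$, and Proposition \ref{Weil} gives
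\[\Big|\bE_xK(x+v)\overline{K(x)}\Big|\ll p^{-\frac12}.\]
Now expand the square. The diagonal terms contribute at most $1/H$, and the other terms are of the above form with $v=(b-b')u\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Technical}]
By \eqref{SizeEq}, $J\log B\ll k^{2R+1}d^{4R}$. Let $k$ be the largest even integer not exceeding
\[c_1\big(n/d^{4R}\big)^{\frac1{2R+1}},\]
where $c_1=c_1(\ell,r)>0$ is small enough for \eqref{FitEq} to hold whenever $k\geq2$. If $k<2$ the proposition is trivial, so assume $k\geq2$. Then $r$, $\kappa$, $M$ and $H$ are all less than $p$. For $M$ this holds because $M\leq|\cU|\leq L$.

If $w(y)\neq0$, then $u=Qw(y)$ is non-zero modulo $p$. By the Cauchy--Schwarz inequality and Lemma \ref{Short},
\[
\Big|\bE_xF_u(x)K(x)\Big|=\Big|\bE_xF(x)\bE_{1\leq b\leq H}K(x+bu)\Big|\ll H^{-\frac12}+p^{-\frac14}\ll\lambda^k.
\]
Here we used $p^{1/4}\geq\sqrt B\geq H$. Combining this with \eqref{SplitEq} and Corollary \ref{Remainder}, we get
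\[A\cdot\Big|\bE_xF(x)K(x)\Big|\ll d^4\lambda^k.\]
On the other hand $\sqrt m\ll d$, so Lemma \ref{Layer} gives $A\gg d^{-1}\big(\lambda+\frac1{16\ell^2}\big)^k$. Therefore
\[
\Big|\bE_xF(x)K(x)\Big|\ll d^5\Big(1+\frac1{16\ell^2\lambda}\Big)^{-k}.
\]
As $\lambda$ depends only on $\ell$, the proposition follows from the choice of $k$. With it, Theorems \ref{Main} and \ref{Mixed} are proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Circuits}]
We use the approximation theorem of \cite{R87,S87}. Given a circuit of size $S$ and depth $\rho$ with the stated gates, a probability measure on its inputs, and $0<\epsilon<\frac12$, there is a polynomial over $\bF_\ell$ of degree at most $(O_\ell(\log(S/\epsilon)))^\rho$ that agrees with the circuit outside a set of measure $\epsilon$.

Let $N$ be $p$ or $pp'$. Take the uniform measure on $[0,N)$ and $\epsilon=\exp(-2n^\gamma)$. The resulting polynomial $P$ has degree $d\ll_\rho n^{\gamma\rho}$, and outside the exceptional set
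\[\sC(x)=\frac1\ell\sum_{a\in\bF_\ell}e_\ell\big(a(P(x)-1)\big).\]
Cut $[0,N)$ into intervals of length $p$ and apply Theorem \ref{Main} to each. Since $(1-4\gamma\rho)/3>\gamma$, we obtain for large $n$
\begin{equation}\label{CircuitEq}
\Big|\bE_{0\leq x<N}\chi(x)\sC(x)\Big|\leq2\exp(-2n^\gamma)
\end{equation}
for every non-principal $\chi$ modulo $p$. When $N=pp'$, the same holds modulo $p'$.

For (1), let $f$ be $1$ on the residues that have the property in question and $-1$ on the other non-zero residues. In both cases $f$ has mean zero, and $\sC$ is correct with probability $\frac12+\bE f\sC$. In the first case $f$ is the Legendre symbol. In the second, summing a geometric series shows that $f$ is a combination of non-principal characters whose coefficients have absolute sum $O(n)$. So \eqref{CircuitEq} gives the claim.

For (2), let $\chi$ and $\chi'$ be the Legendre symbols modulo $p$ and $p'$. On the units modulo $pp'$, the function $\frac12(\chi+\chi')$ is $1$ at the squares, $-1$ at the non-squares of Jacobi symbol $1$, and $0$ elsewhere. Each of the first two sets is a quarter of the units, and the non-units have density $O(2^{-n})$. The difference of the two acceptance probabilities is therefore $O(\exp(-2n^\gamma))$ by \eqref{CircuitEq}.
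\end{proof}

\end{document}
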